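\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,fullpage}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\pr}{\operatorname{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\bX}{\bm{X}}
\newcommand{\bD}{\bm{D}}
\newcommand{\bI}{\bm{I}}
\newcommand{\bJ}{\bm{J}}
\newcommand{\bP}{\bm{P}}
\newcommand{\by}{\bm{y}}
\newcommand{\bz}{\bm{z}}
\newcommand{\bb}{\bm{b}}
\newcommand{\bc}{\bm{c}}
\newcommand{\br}{\bm{r}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bx}{\bm{x}}
\newcommand{\bbeta}{\bm{\beta}}
\newcommand{\ob}{\bar{\bm{b}}}
\newcommand{\oc}{\bar{\bm{c}}}
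\newcommand{\orr}{\bar{\bm{r}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Lt}[1]{\|#1\|_{L^2}}
\newcommand{\dd}{\,\mathrm{d}}

\title{What Path Does Least-Squares Boosting Follow in High Dimensions?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Least-squares boosting, whose infinitesimal version is forward stagewise regression, is usually understood through its resemblance to the lasso. We determine its own limiting behavior under Gaussian designs when the sample size, the dimension and the sparsity grow proportionally. For every aspect ratio, and for step sizes that tend to zero at any rate, the whole coefficient path converges to a scalar process driven by Gaussian noise with memory. This gives the exact test error, training error and degrees of freedom at every stopping time, and the risk of the interpolator that boosting reaches when there are more variables than observations. Each variable enters the model when a Gaussian process first crosses a known boundary, which yields the limiting false discovery proportion and power. The limit departs from the lasso on every initial stretch of the path. The proof rests on a dimension-free stability property of boosting and on a theorem showing that the variables tied for the largest correlation never exhaust the sample size.
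\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose that a response $\by\in\R^n$ and a design $\bX\in\R^{n\times p}$ are related by
\[
\by=\bX\bbeta+\bz,
\]
where $\bbeta$ is unknown and $\bz$ is noise. Least-squares boosting \citep{friedman2001,buhlmann2003} estimates $\bbeta$ by repeating one move: find the variable most correlated with the residual, and change its coefficient by a small amount. As the steps shrink, the procedure becomes forward stagewise regression \citep{efron2004,hastie2007}. A user has to decide when to stop, and would like to know the prediction error at that point and how many of the selected variables are spurious.

Such questions are most delicate when the number of true effects is comparable to $n$. \citet{su2018} showed that in this regime forward stepwise, the lasso and least angle regression select their first spurious variable after a vanishing fraction of the true ones, however strong the effects. The cause is that the signal not yet fitted acts as noise. That result describes the first $o(p)$ selections. To learn what happens afterwards one needs the limit of the whole path. For the lasso, the limit at each penalty is given by \citet{bayati2012}, and \citet{su2017} deduced from it a trade-off between false discoveries and power.

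To our knowledge no such limit is available for boosting. Consistency theory \citep{buhlmann2006} needs much sparser signals, and the optimization bounds of \citet{freund2017} do not determine the risk. \citet{liang2022} give exact asymptotics for boosting in separable classification, where the algorithm converges to the solution of a convex program. Least-squares boosting stopped early is not given by such a program. It agrees with the lasso when the lasso path is monotone, but otherwise depends on its own history \citep{efron2004,hastie2007}. Mean-field theories of iterative methods \citep{celentano2020,celentano2021,han2025} treat Lipschitz updates over a bounded number of iterations or a bounded time, and \citet{liu2026} allow discontinuous updates in a fixed number of iterations. The recent preprint arXiv:2612.10720 also develops an exact theory of boosting; its analysis of matching pursuit, in the part known to us, runs over a fixed number of rounds. In our regime, boosting with step size $\varepsilon$ makes on the order of $p/\varepsilon$ discontinuous choices.

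This paper finds the limit. Let the time $t$ be the reciprocal of the largest absolute correlation with the residual. Informally, a typical coefficient $b(t)$, with true value $\Theta$, and its correlation $c(t)$ obey
\begin{equation}\label{eq:informal}
c(t)=\kappa(t)\{\Theta+\eta(0)\}+\int_0^t R(t,s)\dd\{\eta(s)-b(s)\},
\end{equation}
and $b$ moves only to keep $|c(t)|\le 1/t$. Here $\eta$ is a Gaussian process whose variance is the test error, and $\kappa$ and $R$ are deterministic and fixed by a consistency condition. The formal statement is Theorem~\ref{thm:main} in \S\ref{sec:predict}. It holds for every limit of $n/p$ in $(0,\infty)$.

Three consequences follow. First, the risk and the degrees of freedom of boosting are determined at every stopping time and, when $p>n$, at interpolation. Second, until a variable enters, its correlation is a Gaussian process plus a multiple of its true effect. The ranking of the variables is therefore a first-passage problem (Theorem~\ref{thm:entry}). Third, boosting is not asymptotically the lasso, even for independent designs. It admits strictly more noise variables than the lasso formula gives for the same correlation level and training error (Theorem~\ref{thm:lasso}).

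The main obstacle arises when $p\ge n$. The residual of boosting is stable under perturbation, but a residual no longer determines the coefficients. We overcome this by proving that the fraction of variables tied for the largest correlation stays strictly below $n/p$.

\section{Understanding the Path}\label{sec:theory}

\subsection{Predicting the path}\label{sec:predict}

Limits are taken as $p\to\infty$ unless stated otherwise.

\begin{assumption}\label{ass}
The entries of $\bX$ are independent $\N(0,1/n)$, and $n/p\to\delta\in(0,\infty)$. The noise $\bz\sim\N(\bm 0,\sigma^2\bI)$ is independent of $\bX$, with $\sigma>0$ fixed. The entries of $\bbeta$ are deterministic and uniformly bounded. Their empirical distribution converges to the law of a variable $\Theta$, and the fraction of zero entries converges to $\pr(\Theta=0)$.
\end{assumption}

For coefficients $\bb$, write $\br=\by-\bX\bb$ for the residual and $\bc=\bX^\top\br$ for the correlations. These letters carry the same indices and accents as $\bb$.

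An \emph{$\varepsilon$-boosting path} starts at $\bb^0=\bm 0$. At step $m$ it picks an index $j=j_m$ and adds $a_m\sgn(c^m_j)$ to the $j$th coefficient, where
\begin{equation}\label{eq:boost}
|c_j^m|\ge(1-\varepsilon)\|\bc^m\|_\infty,\qquad 0<a_m\le\varepsilon(1+|c_j^m|).
\end{equation}
Let $m(t)$ be the first $m$ with $t\|\bc^m\|_\infty\le1$, which we require to be finite for the times considered, and put $\bb(t)=\bb^{m(t)}$. Two classical algorithms qualify. Incremental forward stagewise has $a_m=\varepsilon$. Least-squares boosting with learning rate $\nu$ has $a_m=\nu|c^m_j|/\|\bX_j\|^2$ and selects by normalized correlation, so with high probability it satisfies \eqref{eq:boost} with $\varepsilon=2\nu+o(1)$.

The case $\varepsilon=0$ will mean \emph{forward stagewise regression}: an absolutely continuous path $\ob$ with $\ob(0)=\bm 0$ such that
\begin{equation}\label{eq:fs}
t\|\oc(t)\|_\infty\le1,\qquad t\,\bar c_j(t)\,\bar b_j'(t)=|\bar b_j'(t)|\quad\text{for all $j$ and almost all $t$}.
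\end{equation}
Thus only maximally correlated variables move, each in the direction of its correlation.

We now describe the limit. The processes $b,c,g$ below are required to be locally Lipschitz as maps into $L^2$, so they have absolutely continuous paths.

\begin{definition}\label{def:eq}
Processes $(\eta,g,b,c)$ on $[0,\infty)$, a function $\kappa$ and a bounded kernel $R$ solve the \emph{boosting equations} if $\eta$ is centered Gaussian and independent of $\Theta$, $b(0)=0$, and
\begin{align}
&\E\eta(s)\eta(t)=\sigma^2+\delta^{-1}\E\{b(s)-\Theta\}\{b(t)-\Theta\},\label{eq:cov}\\
&g(t)=\kappa(t)\eta(0)+\int_0^tR(t,s)\dd\eta(s),\qquad c(t)=g(t)+\kappa(t)\Theta-\int_0^tR(t,s)\dd b(s),\label{eq:mem}\\
&t|c(t)|\le1,\qquad t\,c(t)\,b'(t)=|b'(t)|\quad\text{for almost all }t,\label{eq:play}\\
&\E b(t)\eta(s)=\delta\E\{\eta(t)-g(t)\}\eta(s)\quad\text{for all }s,t.\label{eq:stein}
\end{align}
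\end{definition}

A solution can be computed by an explicit recursion. For an integer $N$, let $t_k=k/N^2$. Let $\phi$ be a smooth odd function with $0\le\phi'\le1$, with $\phi''$ bounded, and with $(|x|-1-1/N)_+\le|\phi(x)|\le(|x|-1)_+$. Put $F_0=0$ and $F_k(x)=\phi(t_kx)/(Nt_k)$. Starting from $b^0=0$, set $b^{k+1}=b^k+F_k(c^k)$, where
\begin{equation}\label{eq:se}
\begin{gathered}
\E\eta^k\eta^l=\sigma^2+\delta^{-1}\E(b^k-\Theta)(b^l-\Theta),\qquad K_{kl}=\mathbf 1_{k=l}-\delta^{-1}\E\frac{\partial b^k}{\partial\eta^l},\\
g^k=\sum_{l\le k}K_{kl}\eta^l,\qquad c^k=g^k+\sum_{l\le k}K_{kl}(\Theta-b^l),
\end{gathered}
\end{equation}
and $(\eta^k)$ is centered Gaussian and independent of $\Theta$. Each $b^k$ is a function of $\Theta,\eta^0,\ldots,\eta^{k-1}$, so no fixed point has to be found. Let $\eta_N,g_N,b_N,c_N$ interpolate these sequences linearly between the times $t_k$.

\begin{theorem}\label{thm:main}
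Under Assumption~\ref{ass}, the finite-dimensional distributions of $(\Theta,\eta_N,g_N,b_N,c_N)$ converge as $N\to\infty$ to those of a solution $(\Theta,\eta,g,b,c)$ of the boosting equations, with $|\kappa|\le1$ and $|R|\le1$. For any $\varepsilon$-boosting paths with $\varepsilon=\varepsilon_p\to0$, including $\varepsilon=0$, the following limits hold in probability.
\begin{itemize}
\item[(a)] For any times $s_1,\ldots,s_d$, the empirical distribution of $(\beta_j,(b_j(s_i),c_j(s_i))_{i\le d})$ over $j\le p$ converges in quadratic Wasserstein distance to the law of $(\Theta,(b(s_i),c(s_i))_{i\le d})$.
\item[(b)] The test error, training error and degrees of freedom satisfy
\[
\sigma^2+\frac{\|\bb(t)-\bbeta\|^2}{n}\to\E\eta(t)^2,\qquad\frac{\|\br(t)\|^2}{n}\to\E g(t)^2,\qquad\frac{\ip{\bz}{\bX\bb(t)}}{n\sigma^2}\to1-\kappa(t).
\]
\item[(c)] The total length of the steps taken by time $t$, divided by $p$, converges to
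\[
\frac\delta2\int_0^t\{\E g(s)^2-\E g(t)^2\}\dd s.
\]
\end{itemize}
Moreover, for each $T$ there are $C$ and $\varepsilon_0>0$ such that, with probability tending to one, every $\varepsilon$-boosting path with $\varepsilon\le\varepsilon_0$ obeys
\begin{equation}\label{eq:rate}
\sup_{t\le T}\|\bb(t)-\ob(t)\|^2\le C\varepsilon p.
\end{equation}
\end{theorem}

Part (c) converts $t$ into an iteration count, since for incremental forward stagewise the total length is $\varepsilon m(t)$. By \eqref{eq:rate}, the predictions in (a) and (b) also apply to a small fixed step size, with an error $O(\sqrt\varepsilon)$ that does not grow with the dimension.

The next result says to what extent the equations alone identify the limit.

\begin{theorem}\label{thm:unique}
All solutions of the boosting equations have the same function $\kappa$ and the same law of $(\Theta,g,c)$. If $\delta>1$, they have the same law of $(\Theta,\eta,g,b,c)$.
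\end{theorem}

For $\delta\le1$ we do not claim that the equations determine the law of $b$. That law is specified by the recursion \eqref{eq:se}. From now on $(\eta,g,b,c)$ denotes the solution in Theorem~\ref{thm:main}.

\subsection{Predicting the spurious variables}

Call a variable \emph{selected} by time $t$ if the total length of the steps in its coordinate exceeds a tolerance $\tau_p$. For forward stagewise we take $\tau_p=0$, so a variable is selected as soon as it has moved. For positive step sizes we take any $\tau_p\to0$ with $\varepsilon_p/\tau_p\to0$. Let $V(t)$ and $U(t)$ count the selected noise and signal variables, and define
\[
M_\theta(t)=\max_{s\le t}\,s\,|g(s)+\kappa(s)\theta|.
\]

\begin{theorem}\label{thm:entry}
Under Assumption~\ref{ass}, for $\varepsilon_p\to0$ and every $t>0$, in probability,
\[
\frac{V(t)}p\to\pr(\Theta=0)\pr\{M_0(t)\ge1\},\qquad\frac{U(t)}p\to\pr\{\Theta\ne0,\ M_\Theta(t)\ge1\}.
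\]
\end{theorem}

Letting $t$ vary gives the limiting curve of the false discovery proportion $V/(U+V)$ against the power. The curve depends only on $\kappa$ and the Gaussian process $g$. By Theorem~\ref{thm:unique}, it is determined by the boosting equations for every $\delta$.

\subsection{Non-equivalence between boosting and the lasso}

Let $\widehat\bbeta(\lambda)$ minimize $\frac12\|\by-\bX\bb\|^2+\lambda\|\bb\|_1$. Its largest absolute correlation is $\lambda$ whenever $\widehat\bbeta(\lambda)\ne\bm 0$, so $\lambda=1/t$ is the natural matching. Suppose $0<\pr(\Theta=0)<1$. The empirical distribution of $(\beta_j,\widehat\beta_j(\lambda))$ converges to the law of a pair $(\Theta,\widehat b)$, the mean squared residual converges to some $v>0$, and
\begin{equation}\label{eq:lassofpr}
\pr(\widehat b\ne0\mid\Theta=0)=2\Phi(-\lambda/\sqrt v),
\end{equation}
where $\Phi$ is the normal distribution function \citep{bayati2012,miolane2021}.

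\begin{theorem}\label{thm:lasso}
Under Assumption~\ref{ass}, suppose $0<\pr(\Theta=0)<1$ and let $t>0$. Then
\[
\pr\{M_0(t)\ge1\}>2\Phi\bigl(-1/[t\{\E g(t)^2\}^{1/2}]\bigr).
\]
Moreover, there are $s\in(0,t]$ and $\gamma>0$ such that, whenever $\varepsilon_p\to0$, we have $\|\bb(s)-\widehat\bbeta(1/s)\|^2\ge\gamma p$ with probability tending to one.
\end{theorem}

\citet{su2018} proved that the lasso and least angle regression coincide for on the order of $\sqrt{n/\log p}$ steps. Theorem~\ref{thm:lasso} shows that the resemblance between boosting and the lasso does not survive on any initial stretch containing a positive fraction of the variables.

\subsection{Heuristics and insights}

The lasso residual is the projection of $\by$ onto the set $\{\br:t\|\bX^\top\br\|_\infty\le1\}$. The stagewise residual is pushed along by the same set as it shrinks, which makes it a sweeping process in the sense of \citet{moreau1977}. The two scalar limits differ in the same way. If we replace $b'$ by $b$ in \eqref{eq:play} and take $R(t,s)=\kappa(t)$, then $b(t)$ is a soft thresholding of $\Theta+\eta(t)$, and we recover the lasso equations. Boosting constrains the increments, so a noise variable that has entered keeps its coefficient when its correlation recedes. The second term of \eqref{eq:cov} is the unfitted signal that \citet{su2018} identified as the source of early false selections.

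Projections onto convex sets are contractions. Hence the errors made by many small steps do not amplify, a fact related to the subgradient view of boosting in \citet{freund2017}. We may therefore replace the greedy algorithm by a slow thresholded gradient descent, similar to that of \citet{friedman2004}, to which state evolution applies.

This controls the residual. To recover the coefficients we follow the strategy of \citet{bayati2012} for the lasso and invert $\bX$ on the variables near the boundary, which requires that there be fewer than $n$ of them. Suppose there were $n$. They would pin down the residual, which would then not respond to any earlier perturbation of $\by$. The functions $\kappa(t)$ and $R(t,\cdot)$ measure exactly this response, so \eqref{eq:mem} would force $g(t)=0$. But the residual is never zero at a finite time. The rigorous argument must also count variables that touch the boundary without moving. It does so by appending steps that barely change the residual but make those variables appear in its Jacobian.

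\section{Illustrations}

\subsection{Strong signals}

In the setting of \citet{su2018} all true effects have the same size. No increase in that size removes the false discoveries of boosting.

\begin{corollary}\label{cor:strong}
Under Assumption~\ref{ass}, let a fraction $\pi+o(1)$ of the $\beta_j$ equal $M$ and the rest be zero, where $0<\pi<1$ and $|M|\ge\sigma$. For every $u>0$ there is $q>0$, depending only on $(u,\delta,\pi)$, such that the limiting false discovery proportion is at least $q$ whenever the limiting power is at least $u$.
\end{corollary}

\subsection{Boosting to interpolation}

When $p>n$, boosting that is never stopped fits the data exactly. Its risk is given by the end of the limiting path.

\begin{corollary}\label{cor:end}
Under Assumption~\ref{ass} with $\delta\ne1$, the limit $b(\infty)=\lim_{t\to\infty}b(t)$ exists in $L^2$. Let $\bb^\infty$ be the endpoint of forward stagewise, or of least-squares boosting with learning rate $\nu_p\to0$. Then the empirical distribution of $(\beta_j,b_j^\infty)$ converges in probability, in quadratic Wasserstein distance, to the law of $(\Theta,b(\infty))$. In particular, $\|\bb^\infty-\bbeta\|^2/p\to\E\{b(\infty)-\Theta\}^2$.
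\end{corollary}

\section{Discussion}

With small steps, boosting has an exact high-dimensional description that parallels the one for the lasso, with memory in place of a single threshold. It covers prediction and selection along the whole path, for any ratio of $n$ to $p$.

Several questions remain. For a fixed learning rate we obtain only the approximation \eqref{eq:rate}, and an exact limit would need a different argument. For $\delta\le1$ it would be good to characterize the law of $b$ without the recursion. Our stability bounds use the squared loss, and exponential or logistic boosting would require a substitute. Finally, we have not solved \eqref{eq:se} numerically. Doing so would show for which signals optimally stopped boosting predicts better than the optimally tuned lasso.

\appendix
\section{Proofs}

Fix an integer $T\ge1$ and put $L=2+\delta^{-1/2}$. Constants $C$ may depend on $T$ and on the quantities in Assumption~\ref{ass}, but not on $p$, $N$ or $\varepsilon$. We abbreviate ``with probability tending to one'' to w.h.p. For a vector, $|\cdot|$ and $(\cdot)_+$ act coordinatewise, as do scalar functions. We write $\bv=\ob'$ for the velocity of forward stagewise.

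For $N\ge L^2$, \emph{scheme $N$} is the iteration
\[
\bb^0=\bm 0,\qquad\bb^{k+1}=\bb^k+F_k(\bc^k).
\]
Its linear interpolation at the times $t_k$ is $\bb_N(t)$. Step $k$ of the scheme takes place at time $t_k$. Step $m$ of a boosting path takes place at time $s_m=\max_{l\le m}1/\|\bc^l\|_\infty$, so that $m(t)=\min\{m:s_m\ge t\}$. A move of size $a$ in coordinate $j$ at time $s$ has \emph{slack} $|a|\{1/s-|\bar c_j(s)|\}\ge0$. The total slack is the sum over all moves at times less than $T$.

\subsection{Theorem~\ref{thm:main}}

We first state seven lemmas. Their proofs follow the proof of the theorem.

\begin{lemma}\label{lm:design}
W.h.p., $\|\bX\|_{\rm op}\le L$, $\sqrt p/C\le\|\by\|\le C\sqrt p$ and $\sum_j(\bX_j^\top\by)^6\le Cp$. For each $a\in(0,1)$ there are $\gamma_a,C_a>0$ such that w.h.p., for all $\bu\in\R^p$ and all sets $S$ with $|S|\le an$,
\begin{equation}\label{eq:re}
\|\bX_S\bu_S\|\ge\gamma_a\|\bu_S\|,\qquad\|\bu\|\le C_a\bigl(\|\bX\bu\|+p^{-1/2}\|\bu_{S^c}\|_1\bigr).
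\end{equation}
\end{lemma}

\begin{lemma}\label{lm:exact}
A path satisfying \eqref{eq:fs} exists. For any such path, $t\|\orr(t)\|$ is nondecreasing and, almost everywhere,
\begin{equation}\label{eq:ident}
\ip{\orr}{\bX\bv}=t\|\bX\bv\|^2,\qquad\|\bv\|_1=t^2\|\bX\bv\|^2.
\end{equation}
W.h.p., $\|\bv(t)\|\le C\sqrt p$ and $\|\orr(t)\|\ge\sqrt p/C$ on $[0,T]$.
\end{lemma}

\begin{lemma}\label{lm:compare}
W.h.p., the following hold.
\begin{itemize}
\item[(a)] For every $\varepsilon$-boosting path with $\varepsilon\le\varepsilon_0(T)$, the total slack and $\sup_{t\le T}\|\br(t)-\orr(t)\|^2$ are at most $C\varepsilon p$. For $t\le T$, the sum $\sum_{m<m(t)}a_m$ is within $C\varepsilon p$ of $\frac12\int_0^t\{\|\br(s)\|^2-\|\br(t)\|^2\}\dd s$.
\item[(b)] For scheme $N$, the total slack and $\sup_{t\le T}\|\br_N(t)-\orr(t)\|^2$ are at most $Cp/N$. Also
\begin{equation}\label{eq:energy}
\int_0^T\|\bb_N'\|^2\dd t\le Cp,\qquad\int_0^Tt^2\|\br_N'\|^2\dd t\le-\int_0^Tt\ip{\br_N}{\br_N'}\dd t+\frac{Cp}N.
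\end{equation}
\end{itemize}
\end{lemma}

The next lemma is the known state evolution for first-order methods, and we use it without proof. It follows from the state evolution of message passing \citep{bayati2011} by a change of variables; see \citet{celentano2020,celentano2021} and \citet{han2025}. In those papers the residual is written as $g^k=\eta^k-\delta^{-1}\sum_{l<k}\E(\partial b^k/\partial g^l)g^l$. Solving this triangular system gives the matrix $K$ of \eqref{eq:se}.

\begin{lemma}\label{lm:se}
Let $\bz'\sim\N(\bm 0,\bI_n)$ be independent of the data, and let $\vartheta_k$ be constants. Consider finitely many steps
\[
\bb^k=f_k(\bc^0,\ldots,\bc^{k-1}),\qquad\br^k=\by+\vartheta_k\bz'-\bX\bb^k,\qquad\bc^k=\bX^\top\br^k,
\]
where each $f_k$ acts row by row and has bounded continuous first and second derivatives. Define scalar variables by $b^k=f_k(c^0,\ldots,c^{k-1})$ and \eqref{eq:se}, with $\sigma^2+\vartheta_k\vartheta_l$ in place of $\sigma^2$. Then, in probability, the empirical distribution of $(\beta_j,(b^k_j,c^k_j)_k)$ converges in quadratic Wasserstein distance to the law of $(\Theta,(b^k,c^k)_k)$, and
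\[
\frac{\ip{\br^k}{\br^l}}n\to\E g^kg^l,\qquad\frac{\ip{\br^k}{\bz}}n\to\sigma^2\sum_lK_{kl},\qquad\frac{\ip{\br^k}{\bz'}}n\to\sum_lK_{kl}\vartheta_l.
\]
\end{lemma}

Several schemes run on the same data form one iteration of this type, with $K$ block diagonal. By Kolmogorov's extension theorem, all the processes $(\eta_N,g_N,b_N,c_N)$ can therefore be placed on one probability space. There the $\eta_N$ are jointly Gaussian, and
\begin{equation}\label{eq:iso}
\E\eta_N(s)\eta_{N'}(t)=\sigma^2+\delta^{-1}\E\{b_N(s)-\Theta\}\{b_{N'}(t)-\Theta\}.
\end{equation}
Inner products among the $b_N$ and $c_N$, and among the $g_N$, are the limits of the corresponding normalized inner products of vectors. We work on this space. Put $R_{mk}=\sum_{l=k}^mK_{ml}$, and let $\kappa_N(t)=R_{m0}$ for $m=\lfloor tN^2\rfloor$.

\begin{lemma}\label{lm:resid}
As $N\to\infty$, $g_N\to g$ and $c_N\to c$ in $L^2$ and $\kappa_N\to\kappa$, uniformly on $[0,T]$, and the limits are Lipschitz. In probability, $\ip{\orr(s)}{\orr(t)}/n\to\E g(s)g(t)$ and $\ip{\orr(t)}{\bz}/n\to\sigma^2\kappa(t)$. The empirical distribution of $(\beta_j,\bar c_j(\cdot))$ converges to the law of $(\Theta,c)$, both weakly on $\R\times C[0,T]$ and in quadratic Wasserstein distance at finitely many times.
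\end{lemma}

The following lemma relates the kernel to traces of Jacobians. Such traces also appear in the risk estimates of \citet{bellec2024}.

\begin{lemma}\label{lm:trace}
Consider an iteration $\bb^{l+1}=\bb^l+H_l(\bc^l)$ as in Lemma~\ref{lm:se}, and let $R_{mk}$ be computed with all $\vartheta_l=0$. Run the iteration with $\vartheta_l=\vartheta\mathbf 1_{l\ge k}$, and along that run put
\[
\bD_l=\operatorname{diag}H_l'(\bc^l),\qquad\bJ=(\bI-\bX\bD_{m-1}\bX^\top)\cdots(\bI-\bX\bD_k\bX^\top).
\]
If $|\tr\bJ|\le Bn$ w.h.p.\ for every sufficiently small $\vartheta>0$, then $|R_{mk}|\le B$. In particular, $|R_{mk}|\le1$ for scheme $N$.
\end{lemma}

The last lemma is the key step when $\delta\le1$.

\begin{lemma}\label{lm:sat}
For every $t\le T$ we have $\pr\{t|c(t)|=1\}<\delta$. Consequently there are $a<1$ and $\omega>0$ such that w.h.p., for all $t\le T$, the set
\[
S(t)=\{j:\ s|\bar c_j(s)|\ge1-\omega\text{ for some }s\in[0,T]\text{ with }|s-t|\le\omega\}
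\]
has at most $an$ elements.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Coefficients.} Let $s\le t\le\min(s+\omega,T)$, and consider the increments over $[s,t]$ of $\ob$ and of a boosting path. The first is supported on $S(s)$. Outside $S(s)$, each move has slack at least $\omega/T$ times its size. By Lemma~\ref{lm:compare}, the second increment thus has $\ell_1$ norm at most $C\varepsilon p$ outside $S(s)$. The difference $\bu$ of the two increments satisfies $\|\bX\bu\|\le C\sqrt{\varepsilon p}$, so \eqref{eq:re} gives $\|\bu\|\le C\sqrt{\varepsilon p}$. Summing over $\lceil T/\omega\rceil$ intervals proves \eqref{eq:rate}. The same argument gives
\[
\sup_{t\le T}\|\bb_N(t)-\ob(t)\|^2\le Cp/N
\]
for $N^{-2}\le\omega$. Hence $b_N$ is Cauchy in $L^2$ uniformly on $[0,T]$, and so is $\eta_N$ by \eqref{eq:iso}. Call the limits $b$ and $\eta$. They are Lipschitz by Lemma~\ref{lm:exact}. Parts (a) and (b) now follow from Lemmas~\ref{lm:se} and~\ref{lm:resid}, by letting $p\to\infty$ and then $N\to\infty$. Part (c) follows from Lemma~\ref{lm:compare}(a), or from $\|\bv\|_1=t\ip{\orr}{\bX\bv}$ when $\varepsilon=0$. As in the proof of Lemma~\ref{lm:resid}, the empirical distribution of $(\beta_j,\bar b_j(\cdot),\bar c_j(\cdot))$ also converges weakly on $\R\times C[0,T]^2$.

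\emph{Equations \eqref{eq:cov}, \eqref{eq:play} and \eqref{eq:stein}.} The first is the limit of \eqref{eq:iso}. Gaussian integration by parts in \eqref{eq:se} gives $\E b^k\eta^l=\delta\E(\eta^k-g^k)\eta^l$, whose limit is \eqref{eq:stein}. For absolutely continuous $b$, condition \eqref{eq:play} says that $t|c|\le1$, that $b$ is nondecreasing on intervals where $tc>-1$, and that $b$ is nonincreasing on intervals where $tc<1$. These properties hold for each coordinate of \eqref{eq:fs} and are preserved by uniform limits. This proves \eqref{eq:play}.

\emph{Convergence of derivatives.} Since $\oc=\bX^\top\orr$, we have
\[
\E c(t)\{b(s)-b(s')\}=-\delta\E g(t)\{g(s)-g(s')\}.
\]
Taking difference quotients gives $\E(tc)'b'=-\delta\E(tg)'g'$ for almost all $t$. Where $b'\ne0$, the function $tc$ is at an extremum, so $(tc)'b'=0$ almost everywhere. Therefore
\begin{equation}\label{eq:gid}
t\Lt{g'(t)}^2=-\E g(t)g'(t)\quad\text{for almost all }t.
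\end{equation}
By \eqref{eq:energy}, $g_N'$ is bounded in $L^2([0,T];L^2)$, so it converges weakly to $g'$. The second inequality in \eqref{eq:energy}, together with \eqref{eq:gid}, gives
\[
\limsup_N\int_0^Tt^2\Lt{g_N'}^2\dd t\le-\int_0^Tt\E gg'\dd t=\int_0^Tt^2\Lt{g'}^2\dd t.
\]
Thus $tg_N'\to tg'$ strongly. Using the $L^2$ bound near $t=0$, we obtain $\int_0^T\Lt{g_N'-g'}\dd t\to0$.

Now apply \eqref{eq:re} to $\bu=\bb_N'(t)-\bb_{N'}'(t)$ with $S=S(t)$, integrate in $t$, and bound the $\ell_1$ term by the total slack. Letting $p\to\infty$ yields
\[
\int_0^T\Lt{b_N'-b_{N'}'}\dd t\le C\int_0^T\Lt{g_N'-g_{N'}'}\dd t+\frac CN+\frac C{N'}.
\]
Hence $b_N'\to b'$ in $L^1([0,T];L^2)$, and $\eta_N'\to\eta'$ in the same sense by \eqref{eq:iso}.

\emph{Equation \eqref{eq:mem}.} Fix $t$ and let $m=\lfloor tN^2\rfloor$. Put $R_N(t,s)=R_{mk}$ for $s\in(t_{k-1},t_k]$ and $1\le k\le m$, and $R_N(t,s)=0$ for $s>t_m$. Summation by parts in \eqref{eq:se} gives
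\[
g^m=\kappa_N(t)\eta_N(0)+\int_0^tR_N(t,s)\eta_N'(s)\dd s,\qquad c^m=g^m+\kappa_N(t)\Theta-\int_0^tR_N(t,s)b_N'(s)\dd s.
\]
By Lemma~\ref{lm:trace}, $|\kappa_N|\le1$ and $|R_N|\le1$. Let $R(t,\cdot)$ be a weak-$*$ limit point of $R_N(t,\cdot)$ in $L^\infty[0,t]$. The derivatives converge strongly, so both identities pass to the limit and give \eqref{eq:mem}. Since $T$ was arbitrary, the proof is complete.
\end{proof}

We now prove the lemmas.

\begin{proof}[Proof of Lemma~\ref{lm:design}]
The bounds on $\|\bX\|_{\rm op}$ and $\|\by\|$ are standard. Put $A=\|\bbeta\|^2+n\sigma^2$. Given $\by$, the vector $\bX^\top\by$ is normal with mean $\bbeta\|\by\|^2/A$ and covariance $n^{-1}\|\by\|^2(\bI-\bbeta\bbeta^\top/A)$. It can therefore be written as $n^{-1/2}\|\by\|\bm\zeta+\{1+o_{\pr}(1)\}\bbeta$ with $\bm\zeta$ standard normal. This gives the sixth-moment bound.

For a fixed unit vector $\bu$ we have $\pr(\|\bX\bu\|\le2\gamma)\le(C\gamma)^n$. The unit vectors with at most $an$ nonzero entries have a $(\gamma/L)$-net of size at most $2^p(3L/\gamma)^{an}$. For small $\gamma$, a union bound proves the first inequality in \eqref{eq:re}.

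For the second, enlarge $S$ by the $q=\lfloor(1-a)n/2\rfloor$ largest coordinates of $\bu$ outside $S$. The remaining coordinates have Euclidean norm at most $\|\bu_{S^c}\|_1/\sqrt q$. Apply the first inequality, with $(1+a)/2$ in place of $a$, to the enlarged set.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:exact}]
The path is zero until time $1/\|\bX^\top\by\|_\infty$. After that, the polyhedron $\{\br:t\|\bX^\top\br\|_\infty\le1\}$ is locally Lipschitz in $t$ for the Hausdorff distance. By \citet{moreau1977}, there is a locally Lipschitz $\orr$ that stays in this set, with $-\orr'$ in its normal cone almost everywhere. The cone consists of the vectors $\bX\bv$ with $t\bar c_jv_j=|v_j|$ for all $j$. Choose the representation of least Euclidean norm. It is measurable in $t$, and locally bounded since $\|\bv\|_1=t\ip{\orr}{\bX\bv}$. Integrating it gives $\ob$.

For any path satisfying \eqref{eq:fs}, $(t\bar c_j)'=0$ almost everywhere on $\{v_j\ne0\}$. Hence $(t\orr)'=\orr-t\bX\bv$ is orthogonal to $\bX\bv$, which gives \eqref{eq:ident}. It also shows that the derivative of $\|t\orr\|^2$ equals $2t\|(t\orr)'\|^2\ge0$. By \eqref{eq:ident}, $\|\orr\|$ is nonincreasing and $t\|\bX\bv\|\le\|\by\|$.

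Now \eqref{eq:re} with $S=\emptyset$ gives $\|\bv\|\le C\|\bX\bv\|$ on $[0,T]$. Let $A=\{j:t|\bar c_j|=1\}$. Since $t\|\bX\bv\|^2=\ip{\oc}{\bv}\le\|\oc_A\|\|\bv\|$, we obtain
\begin{equation}\label{eq:vbound}
\|\bv(t)\|\le C\|\oc_A(t)\|/t\le C\sqrt p/t.
\end{equation}
Let $\bc^0=\bX^\top\by$. The sixth-moment bound gives $\|(|\bc^0|-1/t)_+\|\le Ct^2\sqrt p$. Therefore
\[
\tfrac12\|\by-\orr(t)\|^2=\int_0^t\ip{\bc^0-\oc}{\bv}\dd s\le\int_0^t\ip{(|\bc^0|-1/s)_+}{|\bv|}\dd s\le Ct^2p.
\]
For $j\in A$ we have $|\bar c_j|\le2|\bar c_j-c_j^0|+2(|c_j^0|-1/(2t))_+$. Hence $\|\oc_A\|\le Ct\sqrt p$, and \eqref{eq:vbound} improves to $\|\bv\|\le C\sqrt p$. Finally, $\|\orr(t)\|\ge\|\by\|/2$ up to a fixed positive time, and after that we use the monotonicity of $t\|\orr(t)\|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:compare}]
For a fixed vector $\br$ with $\bc=\bX^\top\br$, \eqref{eq:fs} gives
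\begin{equation}\label{eq:move}
\frac{\mathrm d}{\mathrm ds}\|\br-\orr(s)\|^2=2\ip{\bc-\oc(s)}{\bv(s)}\le2\ip{(|\bc|-1/s)_+}{|\bv(s)|}.
\end{equation}
In both parts we alternate between moving the algorithm and moving $\orr$.

(a) Let $m<m(T)$ and $e_m=|c^m_{j_m}|$. Then $e_m\ge(1-\varepsilon)/s_m\ge1/(2T)$, so $a_m\le C\varepsilon e_m$ and $1/s_m-e_m\le2\varepsilon e_m$. For small $\varepsilon$,
\[
\|\br^m\|^2-\|\br^{m+1}\|^2=2a_me_m-a_m^2\|\bX_{j_m}\|^2=\{2+O(\varepsilon)\}a_me_m\ge a_me_m.
\]
Thus $\sum_ma_me_m\le Cp$. Expanding the square also gives
\[
\|\br^{m+1}-\orr(s_m)\|^2\le\|\br^m-\orr(s_m)\|^2-2a_m|e_m-1/s_m|-2(\text{slack of step }m)+C\varepsilon a_me_m.
\]
If $s_{m+1}>s_m$, then $\|\bc^{m+1}\|_\infty\le1/s$ for all $s\le s_{m+1}$. By \eqref{eq:move}, the distance from $\br^{m+1}$ to $\orr(s)$ does not increase as $s$ goes from $s_m$ to $s_{m+1}$. Since $\br^0=\orr(s)$ for $s\le s_0$, summing bounds the squared distance, the total slack and $\sum_ma_m|e_m-1/s_m|$ by $C\varepsilon p$. The last of these bounds gives
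\[
\sum_{m<m(t)}a_m=\frac12\sum_{m<m(t)}s_m\bigl(\|\br^m\|^2-\|\br^{m+1}\|^2\bigr)+O(\varepsilon p).
\]
Writing $s_m=\int_0^t\mathbf 1_{m\ge m(s)}\dd s$ completes part (a).

(b) Let $h=N^{-2}$, $\bu^k=\bb^{k+1}-\bb^k$ and $E_k=\|\br^{k+1}-\orr(t_k)\|^2$, so that $E_0=0$. For $k\ge1$, the definition of $F_k$ gives
\[
(|\bc^k|-1/t_k)_+\le N|\bu^k|+1/(Nt_k),\qquad\ip{\bc^k}{\bu^k}\ge N\|\bu^k\|^2+\|\bu^k\|_1/t_k.
\]
By Lemma~\ref{lm:exact}, $\|\bv(s)\|\le C\sqrt p$ and $\|\bv(s)\|_1\le Cs^2p$. Integrating \eqref{eq:move} over $[t_{k-1},t_k]$ yields
\[
\|\br^k-\orr(t_k)\|^2\le E_{k-1}+CN^{-1}\sqrt p\,\|\bu^k\|+CpN^{-3}\le E_{k-1}+\tfrac N2\|\bu^k\|^2+CpN^{-3}.
\]
Since $\|\bX\bu^k\|^2\le N\|\bu^k\|^2$, we also have
\[
E_k\le\|\br^k-\orr(t_k)\|^2-N\|\bu^k\|^2-2(\text{slack of step }k).
\]
Summing over $k\le TN^2$ bounds $\max_kE_k$, the total slack and $N\sum_k\|\bu^k\|^2$ by $Cp/N$. This proves all the claims except the second inequality in \eqref{eq:energy}.

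For that inequality let $\bx^k=t_k\bc^k$, and write $\Delta$ for forward differences. Let $\Psi(\bx)=\sum_j\int_0^{x_j}\phi$, which is nonnegative and vanishes at $\bx^0=\bm 0$. Because $\phi'\le1$ and $t_k\bu^k=\phi(\bx^k)/N$,
\[
Nt_k\ip{\bu^k}{\Delta\bx^k}\ge\Psi(\bx^{k+1})-\Psi(\bx^k)-\tfrac12\|\Delta\bx^k\|^2.
\]
We have $\sum_k\|\Delta\bx^k\|^2\le Cph$ and $\ip{\bu^k}{\Delta\bx^k}=-t_{k+1}\|\Delta\br^k\|^2-h\ip{\br^k}{\Delta\br^k}$. Summing over $k<TN^2$ gives
\[
h^{-1}\sum_kt_kt_{k+1}\|\Delta\br^k\|^2\le-\sum_kt_k\ip{\br^k}{\Delta\br^k}+Cp/N.
\]
The two sums differ from the integrals in \eqref{eq:energy} by $O(ph)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:resid}]
By Lemma~\ref{lm:compare}(b), the residuals and correlations of schemes $N$ and $N'$ differ by at most $C\{p/\min(N,N')\}^{1/2}$ on $[0,T]$. By Lemma~\ref{lm:se}, the sequences $g_N$, $c_N$ and $\kappa_N$ are therefore uniformly Cauchy. Comparing $\orr$ with $\br_N$, and letting $p\to\infty$ and then $N\to\infty$, gives the limits at finitely many times. The Lipschitz property is inherited from Lemma~\ref{lm:exact}. That lemma also bounds the average over $j$ of $\bar c_j(0)^2+\int_0^T\bar c_j'(t)^2\dd t$ by $C$, w.h.p. The laws on $C[0,T]$ with such a bound form a tight family, which gives weak convergence of the paths.
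\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:trace}]
The Jacobian of $\br^m$ with respect to $\bz'$ is $\vartheta\bJ$, which has bounded operator norm when $\|\bX\|_{\rm op}\le L$. Condition on $(\bX,\bz)$. By Gaussian integration by parts, $\ip{\br^m}{\bz'}$ has conditional mean $\vartheta\E(\tr\bJ\mid\bX,\bz)$. By the Gaussian Poincar\'e inequality, its conditional variance is $O(p)$ w.h.p. By Lemma~\ref{lm:se}, $\ip{\br^m}{\bz'}/n\to\vartheta R^\vartheta_{mk}$, where $R^\vartheta$ is the kernel of the perturbed run. Hence $|R^\vartheta_{mk}|\le B$.

Induction in \eqref{eq:se} shows that $R^\vartheta_{mk}\to R_{mk}$ as $\vartheta\to0$, because the $H_l'$ are bounded and continuous. For scheme $N$ we have $\bm 0\preceq\bD_l\preceq L^{-2}\bI$, so every factor of $\bJ$ is a contraction and we may take $B=1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:sat}]
Fix $t\in(0,T]$, put $\lambda=1/t$, and suppose that $\pr\{|c(t)|=\lambda\}\ge\delta$. Fix $a\in(0,1)$ and an integer $\ell$. For small $\rho>0$, choose a smooth function $f$ with $|f'|\le1$ such that
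\[
f(x)=x\mp\lambda\ \text{ if }|x\mp\lambda|\le\rho,\qquad f(x)=0\ \text{ if }\bigl||x|-\lambda\bigr|\ge4\rho.
\]
Run scheme $N=\lceil\rho^{-4}\rceil$ up to step $M=\lfloor tN^2\rfloor$. Then append $\ell$ steps
\[
\bb^{l+1}=\bb^l+L^{-2}f(\bc^l),\qquad M\le l<m:=M+\ell.
\]
In this proof $o(1)$ denotes a quantity that tends to zero with $\rho$, for fixed $a$ and $\ell$. All bounds hold w.h.p.\ for fixed $\rho$.

\emph{The appended steps barely move.} Let $w_\rho=\pr\{0<\lambda-|c(t)|\le5\rho\}=o(1)$. Since $f(\pm\lambda)=0$, we have $\E f(c(t))^2\le16\rho^2w_\rho$. By Lemma~\ref{lm:compare}(b), $\|\br^M-\orr(t)\|\le C\rho^2\sqrt p$. As $f$ is $1$-Lipschitz, Lemma~\ref{lm:resid} and induction over the $\ell$ steps give
\begin{equation}\label{eq:small}
\|\bb^l-\bb^M\|+\|\br^l-\orr(t)\|+\|\bc^l-\oc(t)\|\le o(1)\rho\sqrt p,\qquad M\le l\le m.
\end{equation}
The same bound holds along the perturbed runs of Lemma~\ref{lm:trace} when $\vartheta$ is small enough.

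\emph{Their Jacobian is small.} Let $S=\{j:|\bar c_j(t)|>\lambda-\rho/2\}$. Our supposition and Lemma~\ref{lm:resid} give $|S|\ge an$. For $M\le l<m$, we have $f'(c_j^l)=\mathbf 1_{j\in S}$ unless
\[
|c_j^l-\bar c_j(t)|>\rho/2\quad\text{or}\quad\rho/2\le\lambda-|\bar c_j(t)|\le5\rho.
\]
By \eqref{eq:small} and $w_\rho=o(1)$, there are only $o(1)p$ such indices. Each appended factor of $\bJ$ has norm at most $2$. Their product therefore differs from $(\bI-L^{-2}\bX_S\bX_S^\top)^\ell$ by a matrix of rank $o(1)n$ and norm at most $2^\ell+1$. By \eqref{eq:re}, $\bX_S\bX_S^\top$ has at least $\lfloor an\rfloor$ eigenvalues no smaller than $\gamma_a^2$. So the product has nuclear norm at most $Bn$, where
\[
B=1-a+(1-\gamma_a^2/L^2)^\ell+o(1).
\]
The earlier factors of $\bJ$ are contractions. Lemma~\ref{lm:trace} now gives $|R_{mk}|\le B$ for $k\le M$, and $|R_{mk}|\le2^\ell$ for $k>M$.

\emph{Contradiction.} In the state evolution of this iteration,
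\[
g^m=R_{m0}\eta^0+\sum_{k=1}^mR_{mk}(\eta^k-\eta^{k-1}),\qquad\Lt{\eta^k-\eta^{k-1}}=\delta^{-1/2}\Lt{b^k-b^{k-1}}.
\]
By \eqref{eq:energy} and the Cauchy--Schwarz inequality, the norms of the increments with $k\le M$ sum to at most a constant $C$ that does not depend on $a$, $\ell$ or $\rho$. By \eqref{eq:small}, those with $k>M$ sum to $o(1)$. Thus $\Lt{g^m}\le CB+o(1)$. On the other hand, \eqref{eq:small} and Lemma~\ref{lm:exact} give $\Lt{g^m}\ge1/C-o(1)$. Choosing $a$ close to $1$, then $\ell$ large, and then $\rho$ small gives a contradiction. This proves the first claim, which is trivial at $t=0$.

The paths of $c$ are continuous. For each $t\le T$ there is therefore $\omega_t>0$ with
\[
\pr\Bigl\{\max_{s\in[0,T],\,|s-t|\le2\omega_t}s|c(s)|\ge1-\omega_t\Bigr\}<\delta.
\]
Cover $[0,T]$ by finitely many intervals $(t-\omega_t,t+\omega_t)$, and let $\omega$ be the smallest of the corresponding $\omega_t$. The displayed events are closed sets of paths, so Lemma~\ref{lm:resid} and the portmanteau theorem give the second claim.
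\end{proof}

\subsection{Theorem~\ref{thm:unique}}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Take two solutions on $[0,T]$, indexed by $i=1,2$, and write $w_i=b_i-\Theta$. We first couple them so that
\begin{equation}\label{eq:couple}
\E\eta_i(s)\eta_j(t)=\sigma^2+\delta^{-1}\E w_i(s)w_j(t),\qquad i,j\in\{1,2\}.
\end{equation}
Represent $(b_i,c_i)$ as a measurable function of $(\Theta,\eta_i,\xi_i)$, where $\xi_1,\xi_2$ are independent uniform variables, independent of everything else. Let $\mathcal K$ be the set of possible cross-covariance functions of a jointly Gaussian pair $(\eta_1,\eta_2)$ with the given marginals. This set is nonempty and convex. Its elements are uniformly bounded and Lipschitz, so it is compact in $C([0,T]^2)$.

Each element of $\mathcal K$ defines a coupling, with $(\eta_1,\eta_2)$ independent of $\Theta$. Map the element to the function $\sigma^2+\delta^{-1}\E w_1(s)w_2(t)$, which lies in $\mathcal K$ by \eqref{eq:cov}. The map is continuous. Indeed, $w_i(t)$ can be approximated in $L^2$ by bounded continuous functions of $\Theta$, $\xi_i$ and finitely many values of $\eta_i$, and the error does not depend on the coupling. Schauder's fixed point theorem gives \eqref{eq:couple}.

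Let $\mathcal G$ be the closed linear span of $\eta_1$ and $\eta_2$. An element of $\mathcal G$ that is orthogonal to $\eta_j$ is independent of $b_j$. Hence \eqref{eq:stein} extends to
\begin{equation}\label{eq:stein2}
\E w_j(t)G=\delta\E\{\eta_j(t)-g_j(t)\}G,\qquad G\in\mathcal G.
\end{equation}
Put $\mu_i=g_i-c_i$. By \eqref{eq:mem}, $\mu_i(t)=\kappa_i(t)w_i(0)+\int_0^tR_i(t,s)\dd w_i(s)$ is the same linear functional of $w_i$ as $g_i(t)$ is of $\eta_i$. So \eqref{eq:couple} gives
\begin{equation}\label{eq:iso2}
\begin{aligned}
\E g_i(t)\eta_j(s)&=\sigma^2\kappa_i(t)+\delta^{-1}\E\mu_i(t)w_j(s),\\
\E g_i(t)g_j(s)&=\sigma^2\kappa_i(t)\kappa_j(s)+\delta^{-1}\E\mu_i(t)\mu_j(s).
\end{aligned}
\end{equation}
Combining the first line with \eqref{eq:stein2}, we get $\E c_i(t)w_j(s)=\delta\sigma^2\kappa_i(t)-\delta\E g_i(t)g_j(s)$. Differentiating in $s$ and using \eqref{eq:play},
\[
\frac{\mathrm d}{\mathrm dt}\Lt{g_1-g_2}^2=-\frac2\delta\E(c_1-c_2)(b_1'-b_2')\le0.
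\]
At time zero, \eqref{eq:stein2} gives $g_i(0)=\eta_i(0)$, and \eqref{eq:couple} gives $\eta_1(0)=\eta_2(0)$. Thus $g_1=g_2$. The second line of \eqref{eq:iso2} then forces $\kappa_1=\kappa_2$ and $\mu_1=\mu_2$, so $c_1=c_2$.

Finally, by \eqref{eq:stein2}, the projection of $b_1(t)-b_2(t)$ onto $\mathcal G$ is $\delta\{\eta_1(t)-\eta_2(t)\}$. By \eqref{eq:couple}, its norm is $\sqrt\delta\,\Lt{b_1(t)-b_2(t)}$. For $\delta>1$ this is possible only if $b_1=b_2$, and then $\eta_1=\eta_2$.
\end{proof}

\subsection{Theorem~\ref{thm:entry}}

\begin{proof}[Proof of Theorem~\ref{thm:entry}]
Consider the events
\[
A=\Bigl\{\max_{s\le t}|b(s)|>0\Bigr\},\qquad A'=\Bigl\{\max_{s\le t}s|c(s)|=1\Bigr\}.
\]
As long as $b$ has not moved, \eqref{eq:mem} reads $c=g+\kappa\Theta$. By \eqref{eq:play}, $b$ does not move before $s|c(s)|$ first reaches $1$. Hence, almost surely,
\[
\{M_\Theta(t)>1\}\subset A\subset A'\subset\{M_\Theta(t)\ge1\}.
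\]
Ylvisaker's theorem states that a continuous Gaussian process on a compact interval, with positive variance, almost surely has no local extremum at a prescribed level \citep[Chapter~1]{azais2009}. By Lemmas~\ref{lm:exact} and~\ref{lm:resid}, $g$ has positive variance. Apply the theorem to $s\{g(s)+\kappa(s)\theta\}$ on $[s_0,t]$ and let $s_0\downarrow0$. This gives $\pr\{M_\theta(t)=1\}=0$ for each $\theta$. The four events therefore agree almost surely.

The fraction of zero coefficients converges to $\pr(\Theta=0)$. So the convergence of empirical distributions holds separately for the noise variables and the signal variables, and the following two bounds apply to each group.

For the lower bound, fix $x>0$ and finitely many times $s_i\le t$. Eventually $\tau_p<x$, and then every $j$ with $\max_i|b_j(s_i)|>x$ is selected. Apply Theorem~\ref{thm:main}(a), refine the times, and let $x\downarrow0$. The limiting selected fraction is at least the probability of $A$.

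For the upper bound, fix $x>0$ and consider the indices with $\max_{s\le t}s|\bar c_j(s)|<1-x$. Forward stagewise does not move them. For positive step sizes, Lemma~\ref{lm:compare}(a) bounds the total length of their steps by $C\varepsilon_pp/x$. At most $C\varepsilon_pp/(x\tau_p)=o(p)$ of them are therefore selected. Apply Lemma~\ref{lm:resid} to the remaining indices and let $x\downarrow0$. The limiting selected fraction is at most the probability of $A'$. Since $g$ is independent of $\Theta$, the theorem follows.
\end{proof}

\subsection{Theorem~\ref{thm:lasso}}

\begin{proof}[Proof of Theorem~\ref{thm:lasso}]
Suppose that all $g(s)$ with $s\le t$ are multiples of one variable. Then $g(s)=\psi(s)g(0)$ for a Lipschitz function $\psi$ with $\psi(0)=1$. By \eqref{eq:gid}, almost everywhere either $\psi'=0$ or $\psi'=-\psi/s$. The second option is impossible near zero, so $g$ is constant there. By \eqref{eq:iso2} with $i=j$, the process $c$ is then constant near zero as well. But $c(0)=\Theta+\eta(0)$ is unbounded, which contradicts $s|c(s)|\le1$.

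Hence $(g(s),g(t))$ is a nondegenerate normal pair for some $s\in(0,t)$. The event $\{s|g(s)|>1,\ t|g(t)|<1\}$ has positive probability, and the first claim follows.

Suppose that the second claim fails. By \eqref{eq:rate} it then fails for forward stagewise. So for each $s\in(0,t]$ there is a subsequence along which $\|\ob(s)-\widehat\bbeta(1/s)\|^2=o(p)$ with probability bounded away from zero, after allowing the bound on that probability to depend on the tolerance in $o(p)$. All the limits involved are deterministic. Therefore $(\Theta,b(s))$ has the limiting law of the lasso, $\E g(s)^2$ is its limiting mean squared residual, and its optimality condition passes to the limit:
\[
s\,c(s)\,b(s)=|b(s)|.
\]
Together with \eqref{eq:play}, this gives $bb'\ge0$, so $|b|$ is nondecreasing on $[0,t]$. By the proof of Theorem~\ref{thm:entry},
\[
\pr\{b(t)\ne0\mid\Theta=0\}=\pr\{M_0(t)\ge1\}.
\]
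By the first claim, this contradicts \eqref{eq:lassofpr}.
\end{proof}

\subsection{Corollaries~\ref{cor:strong} and~\ref{cor:end}}

\begin{proof}[Proof of Corollary~\ref{cor:strong}]
Rescaling $\by$ only rescales forward stagewise and its time, so we may assume $M=1$ and $\sigma\le1$. With $T=1$, the constants in Lemmas~\ref{lm:design} and~\ref{lm:exact} then depend only on $(\delta,\pi)$. In particular, $\E\max_{s\le1}c(s)^2\le C$ and $\Lt{g(s)}\ge1/C$ for $s\le1$.

By the proof of Theorem~\ref{thm:entry}, the limiting selected fraction at a time $t\le1$ is at most $Ct^2$. Power at least $u$ therefore requires $t\ge t_u=\min\{1,(\pi u/C)^{1/2}\}$. Since $t\Lt{g(t)}$ is nondecreasing, the limit of $V(t)/p$ is at least $q=2(1-\pi)\Phi(-C/t_u)$. The false discovery proportion is at least $V(t)/p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:end}]
Let $\bP$ project onto the column space of $\bX$. As $\delta\ne1$, the nonzero singular values of $\bX$ are bounded below w.h.p. Hence $\|\bP\br\|\le C\|\bc\|\le C\sqrt p\,\|\bc\|_\infty$. In this proof $C$ does not depend on $t$.

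For forward stagewise, \eqref{eq:ident} gives $\|\bv(s)\|_1\le\|\bP\orr(s)\|^2\le Cp/s^2$. The total length of the path after time $t$ is thus at most $Cp/t$. For least-squares boosting, every step satisfies
\[
\|\bP\br^m\|^2-\|\bP\br^{m+1}\|^2\ge a_m|c^m_{j_m}|\ge\frac{a_m\|\bP\br^m\|}{C\sqrt p}.
\]
Hence $a_m\le C\sqrt p\,(\|\bP\br^m\|-\|\bP\br^{m+1}\|)$, and the total length after time $t$ is again at most $Cp/t$.

In both cases $\bb^\infty$ exists, and $\|\bX\{\bb^\infty-\bb(t)\}\|\le2\|\bP\br(t)\|\le C\sqrt p/t$. Then \eqref{eq:re} with $S=\emptyset$ gives $\|\bb^\infty-\bb(t)\|\le C\sqrt p/t$. By Theorem~\ref{thm:main}(a), $b(t)$ is Cauchy in $L^2$ as $t\to\infty$. Letting $p\to\infty$ and then $t\to\infty$ proves the corollary.
\end{proof}

\end{document}
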